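\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Thm}{Theorem}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\g}{\mathfrak g}
\newcommand{\calA}{\mathcal A}
\newcommand{\calL}{\mathcal L}
\newcommand{\Fl}{\mathcal F\ell}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Adm}{\mathrm{Adm}}
\newcommand{\Wa}{W_{\mathrm{aff}}}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\te}{\tilde e}
\newcommand{\tf}{\tilde f}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\val}{val}

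\title[The coherence conjecture and crystals]{The coherence conjecture of Pappas and Rapoport as an isomorphism of crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The coherence conjecture of Pappas and Rapoport, proved by Zhu, says that the dimension of the space of sections of an ample line bundle on an admissible union of affine Schubert varieties depends only on the central charge. We prove that the canonical basis of this space is in explicit bijection with one finite affine crystal, which is the same for all parahorics and all line bundles of that central charge. The bijection is the restriction of an isomorphism of crystals, and it comes from a degeneration of modules over the positive half of the quantum affine algebra. This holds in every affine type and for every coweight.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

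This paper strengthens the coherence conjecture of Pappas and Rapoport \cite{PR}, now a theorem of Zhu \cite{Zh}, from an equality of dimensions to a bijection of canonical bases. The exact statements are in \S\ref{statements}. Here we give an informal account of them and of their proofs.

Let $G$ be a simply-connected, absolutely almost simple, tamely ramified group over $k(\!(t)\!)$, with split form $H$. A dominant coweight $\mu$ of $H_{\mathrm{ad}}$ determines a Schubert variety $\Gr_{\le\mu}$ in the affine Grassmannian of $H$. It also determines a union $\calA^Y(\mu)^\circ$ of Schubert varieties in each partial affine flag variety $\Fl^Y$ of $G$. These unions are the special fibers of local models. Zhu's theorem \cite[Theorem 2]{Zh} states that
\begin{equation}\label{zhu}
\dim H^0(\calA^Y(\mu)^\circ,\calL)=\dim H^0(\Gr_{\le\mu},\calL_b^{c})
\end{equation}
for every ample line bundle $\calL$ on $\Fl^Y$ of central charge $c$. Here $\calL_b$ is the ample generator of the Picard group of the affine Grassmannian. Zhu proves this by showing that $\Gr_{\le\mu}$ degenerates flatly to $\calA^Y(\mu)^\circ$, using nearby cycles and Frobenius splitting.

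The theorem has since been developed in two directions. The description of the special fiber was extended to wildly ramified groups \cite{FHLR,GL}. Hong and Yu \cite{HY} refined \eqref{zhu} to an isomorphism of representations of a maximal torus, and of a Levi subgroup in characteristic zero. See also \cite{Fe} for an algebraic version in type $A$.

Both sides of \eqref{zhu} have canonical bases. If $\calL$ corresponds to the dominant affine weight $\La$, then the basis on the left is indexed by a union $B(\La;\mu)$ of Demazure crystals in the highest weight crystal $B(\La)$. For different $\La$ these sets lie in different crystals, and the results above do not relate their elements. We prove the following.

\medskip
\noindent\textbf{Coherence for crystals.} \emph{There is a finite affine crystal $B_{c,\mu}$ such that, for every dominant $\La$ of level $c$, there is a unique isomorphism $B(\La)\cong B(\La^\circ)\otimes B_{c,\mu}$, and it restricts to a bijection}
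\[B(\La;\mu)\cong u_{\La^\circ}\otimes B_{c,\mu}.\]

\noindent Here $\La^\circ$ is the image of $\La$ under a diagram automorphism, and $B_{c,\mu}$ is the crystal of a tensor product $M_{c,\mu}$ of Kirillov--Reshetikhin (KR) modules. We give a formula for the bijection. We also show that, for each $\La$, the module $M_{c,\mu}$ degenerates to the corresponding sum of quantum Demazure modules. One consequence is a formula for the loop rotation weights on the left side of \eqref{zhu}. These are not determined by the isomorphisms of \cite{HY}.

The relation between perfect crystals \cite{KMN1} and Demazure crystals has a long history, see \cite{KMOU}. For $\La^\circ=c\La_0$ the set $B(\La;\mu)$ is a single Demazure crystal. In that case the bijection is due to Fourier, Schilling and Shimozono \cite{FSS} and Schilling and Tingley \cite{ST} in the nonexceptional types, and to Kashiwara \cite{K4} for fundamental modules. Arbitrary $\La$ were treated in type $A_1^{(1)}$ by Foda, Misra and Okado \cite{FMO}. The content of the coherence conjecture lies in the general $\La$, for which $\calA^Y(\mu)^\circ$ is reducible, and to our knowledge the admissible set has not appeared in this context before. The results of \cite{OS,FOS,NS} on the existence and perfectness of KR crystals do not cover all exceptional types. We therefore assume neither property. What we need of them comes out of the proof.

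The proof has three steps.
\begin{enumerate}
\item The cardinality of $B(\La;\mu)$ depends only on $c$ and $\mu$. This follows from a short argument with Demazure operators.
\item For each extremal weight $\la$ of $M_{c,\mu}$, the element $u_{\La^\circ}\otimes u_\la$ is extremal. To see this, we follow it along galleries that pass far from the base alcove. There only the edges of the weight polytope of $M_{c,\mu}$ matter.
\item $B(\La;\mu)$ is mapped into $u_{\La^\circ}\otimes B_{c,\mu}$. The point is that suitable PBW monomials send extremal vectors into the crystal lattice, in $V(\La)$ and in $M_{c,\mu}$ alike.
\end{enumerate}
A comparison of cardinalities then finishes the argument. For split $G$ we do not use \eqref{zhu}. For ramified $G$ we use it for one special parahoric, in order to compare $G$ with $H$.

The paper is organized as follows. In \S\ref{review} we fix the setting and state the theorems. Step (1) is \S\ref{count}. In \S\ref{polar} we develop what we need about polarized modules, and recall the KR modules. Steps (2) and (3) are \S\ref{PfI} and \S\ref{PfII}. There are two appendices. The first (\S\ref{odd}) contains an extra computation for the ramified odd unitary groups. The second (\S\ref{positive}) proves that the invariant form on a KR module is positive definite.

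\medskip
\noindent\textbf{Notations.} The field $k$ is algebraically closed. We use Kashiwara's convention for tensor products of crystals: $\tf_i$ acts on the first factor of $y\otimes b$ if $\vp_i(y)>\ve_i(b)$, and $\te_i$ does so if $\vp_i(y)\ge\ve_i(b)$. Otherwise they act on the second factor. We write $\te_i^{\max}b=\te_i^{\ve_i(b)}b$ and $\tf_i^{\max}b=\tf_i^{\vp_i(b)}b$.

\section{Review of the setting, formulation of the theorems}\label{review}

\subsection{Root data and admissible sets}
Let $\g$ be the affine Kac--Moody algebra whose flag varieties are the $\Fl^Y$, see \cite{PR}. It has type $X_N^{(e)}$, where $X_N$ is the type of $H$ and $e$ is the degree of the splitting field of $G$. Every affine type occurs. We number the nodes $I=\{0,\dots,n\}$ as in \cite{Kac}. Let $\alpha_i$, $h_i$, $\La_i$ be the simple roots, simple coroots and fundamental weights. Let $K=\sum a_i^\vee h_i$ be the canonical central element, so that $a_0^\vee=1$.

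Unless we say otherwise, weights are taken modulo the null root $\delta$, that is, in $P=\bigoplus\Z\La_i$. The level of $\eta$ is $\pair K\eta$, and $E_c\subset P\otimes\R$ is the affine subspace of level $c$. For $c>0$ the real coroots cut $E_c$ into alcoves. The dominant weights of level $c$ lie in the closure of the base alcove $\mathbf a$.

Let $\Wa=\langle s_i\mid i\in I\rangle$ and $W_0=\langle s_i\mid i\ne0\rangle$. For $r\ne0$ put $\varpi_r=\La_r-a_r^\vee\La_0$, and let $k_r$ be the least positive integer such that $h_r+k_rK$ is a real coroot. Thus $k_r=1$ if $\g$ is twisted, and $k_r\in\{1,2,3\}$ in general. The Iwahori--Weyl group of $G_{\mathrm{ad}}$ is
\[\widetilde W=W_0\ltimes\textstyle\bigoplus_{r\neq0}\Z k_r\varpi_r,\qquad t_\nu(\eta)=\eta+\pair K\eta\nu .\]
It acts on $E_0$ through $W_0$. A coweight $\mu$ of $H_{\mathrm{ad}}$ has an image $\bar\mu$ in the translation lattice, and the fundamental coweights map to the $k_r\varpi_r$.\footnote{The opposite sign convention for $t_\nu$ replaces $\mu$ by $-w_0\mu$. This does not change the right side of \eqref{zhu}.}

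Fix a dominant $\mu\neq0$. Let $\tau$ be the element of length zero in $t_{\bar\mu}\Wa$, and put
\[\Adm(\mu)=\{w\in\widetilde W\mid w\le t_\nu\text{ for some }\nu\in W_0\bar\mu\},\qquad \Adm(\mu)^\circ=\tau^{-1}\Adm(\mu).\]
For a nonempty $Y\subset I$ let $W^Y=\langle s_i\mid i\notin Y\rangle$. The variety $\calA^Y(\mu)^\circ\subset\Fl^Y$ is the union of the Schubert varieties indexed by $\tau^{-1}W^Y\Adm(\mu)W^Y$. By Lemma \ref{central} below, this set equals $\Adm(\mu)^\circ W^Y$. For split $G$ we have $\Gr_{\le\mu}=\calA^{\{0\}}(\mu)^\circ$. We write $d(c,\mu)$ for the right side of \eqref{zhu}.

\subsection{Demazure modules and their crystals}
Let $U$ be the quantum affine algebra of $\g$ over $\Q(q)$, without the derivation. It has generators $e_i,f_i,t_i^{\pm1}$, and $q_i=q^{d_i}$, where the $d_i$ are the coprime positive integers that symmetrize the Cartan matrix. The coproduct is
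\[\Delta e_i=e_i\otimes t_i^{-1}+1\otimes e_i,\qquad \Delta f_i=f_i\otimes1+t_i\otimes f_i.\]
Let $U^+$ be the subalgebra generated by the $e_i$. For dominant $\La$, let $V(\La)$ be the integrable highest weight module and $B(\La)$ its crystal. We write $u_{w\La}$ both for an extremal vector and for its class in $B(\La)$.

By \cite{K2}, the Demazure module $V_w(\La)=U^+u_{w\La}$ is spanned by the canonical basis elements indexed by a subset $B_w(\La)\subset B(\La)$. The set $B_w(\La)\cup\{0\}$ is stable under all $\te_i$, and
\begin{equation}\label{dem}
\textstyle\bigcup_{a\ge0}\tf_i^aB_w(\La)\setminus\{0\}=B_{s_i*w}(\La).
\end{equation}
Here $*$ is the Demazure product, so that $s_i*w=\max(w,s_iw)$. Put
\[V(\La;\mu)=\sum_{w\in\Adm(\mu)^\circ}V_w(\La),\qquad B(\La;\mu)=\bigcup_{w\in\Adm(\mu)^\circ}B_w(\La).\]
The ample line bundles on $\Fl^Y$ are the $\calL(\La)$ with $\La=\sum_{i\in Y}n_i\La_i$ and all $n_i>0$. The central charge of $\calL(\La)$ is the level of $\La$. The space $H^0(\calA^Y(\mu)^\circ,\calL(\La))$ is dual to the specialization of $V(\La;\mu)$ to $k$ at $q=1$, see \cite{Li2} and \cite[\S10]{PR}. It therefore has a canonical basis indexed by $B(\La;\mu)$.

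Let $\La$ have level $c\ge1$, and put $\La^\circ=\tau^{-1}\La$. The elements of $cW_0\bar\mu$ will be called \emph{vertices}. For a vertex $\la$, let $w_\la$ be the shortest element of $\Wa$ with $w_\la\La=\La^\circ+\la$. Since $\tau^{-1}t_\nu\La=\La^\circ+c\tau^{-1}\nu$, we have $B(\La;\mu)=\bigcup_\la B_{w_\la}(\La)$.

If $h$ is a positive real coroot with $w_\la^{-1}h<0$, then $\pair h{\La^\circ+\la}<0$ by the minimality of $w_\la$. As $\La^\circ$ is dominant, we get
\begin{equation}\label{inv}
h>0,\quad w_\la^{-1}h<0\quad\Longrightarrow\quad\pair h\la<0.
\end{equation}

\subsection{The main theorems}\label{statements}
Let $M^{r,s}$ be the KR module of extremal weight $s\varpi_r$ (see \S\ref{KR}). Write $\mu$ as a sum of fundamental coweights, in any order, and let $k_{r_1}\varpi_{r_1},\dots,k_{r_m}\varpi_{r_m}$ be their images. Put
\[M_{c,\mu}=M^{r_1,ck_{r_1}}\otimes\cdots\otimes M^{r_m,ck_{r_m}}.\]
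Each vertex $\la$ is a weight of $M_{c,\mu}$ of multiplicity one. We write $u_\la$ for the corresponding vector or crystal element. Recall that a crystal pseudobase \cite{KMN2} is a crystal base up to signs. It defines a crystal.

\begin{Thm}\label{MainI}
The module $M_{c,\mu}$ has a crystal pseudobase, and its crystal $B_{c,\mu}$ has $d(c,\mu)$ elements. For every dominant $\La$ of level $c$ there is a unique isomorphism of crystals $\phi_\La:B(\La)\to B(\La^\circ)\otimes B_{c,\mu}$. It has the following properties.
\begin{enumerate}
\item[(i)] $\phi_\La(B(\La;\mu))=u_{\La^\circ}\otimes B_{c,\mu}$.
\item[(ii)] Let $\la$ be a vertex, $w_\la=s_{i_1}\cdots s_{i_l}$ a reduced expression, and $x\in B_{w_\la}(\La)$. Put $x_0=x$, $a_j=\vp_{i_j}(x_{j-1})$ and $x_j=\te_{i_j}^{\max}x_{j-1}$. Then
\[\phi_\La(x)=u_{\La^\circ}\otimes\te_{i_1}^{a_1}\tf_{i_1}^{\max}\cdots\te_{i_l}^{a_l}\tf_{i_l}^{\max}u_{w_\la^{-1}\la}.\]
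\end{enumerate}
\end{Thm}

Taking cardinalities in (i) gives \eqref{zhu}. The next theorem is a quantum counterpart of Zhu's degeneration. We grade $V(\La)$ by giving $u_\La$ degree $0$ and each $f_i$ degree $1$.

\begin{Thm}\label{MainII}
For every dominant $\La$ of level $c$ there is a finite decreasing filtration $F^\bullet$ of $M_{c,\mu}$, with $e_iF^j\subset F^{j-1}$, such that $\operatorname{gr}_FM_{c,\mu}\cong V(\La;\mu)$ as graded $U^+$-modules. The isomorphism shifts weights by $\La^\circ$.
\end{Thm}

In Theorem \ref{MainII}, scalars are extended as in \S\ref{lattices}. Define $b_\La\in B_{c,\mu}$ by $\phi_\La(u_\La)=u_{\La^\circ}\otimes b_\La$.

\begin{cor}\label{cor}
Let $\La$ and $\La'$ be dominant of level $c$.
\begin{enumerate}
\item[(a)] Theorem \ref{MainI} gives a bijection $B(\La;\mu)\to B(\La';\mu)$. It shifts weights by $\La'^\circ-\La^\circ$, and it commutes with $\te_i,\tf_i$ whenever $h_i$ vanishes on $\La^\circ$ and $\La'^\circ$. For split $G$ and $\La'=c\La_0$, it is a bijection between the canonical bases of the two sides of \eqref{zhu}.
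\item[(b)] For every $w\in\Wa$, the map $\phi_\La$ sends $\bigcup_{v\in\Adm(\mu)^\circ}B_{w*v}(\La)$ onto $B_w(\La^\circ)\otimes B_{c,\mu}$.
\item[(c)] Let $\mathsf H$ be the energy function of $B_{c,\mu}\otimes B_{c,\mu}$, and let $\phi_\La(x)=u_{\La^\circ}\otimes b$. Then the loop degree of $x$, that is, the number of operators $\tf_0$ on any path from $u_\La$ to $x$, equals $\mathsf H(b_{\La^\circ}\otimes b)-\mathsf H(b_{\La^\circ}\otimes b_\La)$.
\end{enumerate}
\end{cor}

\begin{rmk}
(i) Let $G=\mathrm{SL}_2$, let $\mu$ be minuscule and let $\La=n_0\La_0+n_1\La_1$ with $n_0,n_1>0$. Then $\calA^Y(\mu)^\circ$ is a union of two lines, and $B(\La;\mu)$ consists of a $0$-string and a $1$-string starting at $u_\La$. The crystal $B_{c,\mu}$ is a chain of $c+1$ elements, with $1$-arrows in one direction and $0$-arrows in the other. Changing $\La$ moves $b_\La$ along the chain.

(ii) For ramified $G$, part (a) compares all the spaces on the left of \eqref{zhu}. The right side belongs to a different affine algebra, and we do not construct a bijection with its canonical basis.
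\end{rmk}

\section{Admissible sets and Demazure operators}\label{count}

Put $\Sigma=\Adm(\mu)$.

\begin{lem}\label{central}
For every $i\in I$ we have $\Sigma\cup s_i\Sigma=\Sigma\cup\Sigma s_i$.
\end{lem}
\begin{proof}
By the lifting property of the Bruhat order, the left side is the lower set generated by the $t_\nu$ and $s_it_\nu$ for $\nu\in W_0\bar\mu$. The right side is generated by the $t_\nu$ and $t_\nu s_i$. Now use $s_it_\nu=t_{s_i\nu}s_i$.
\end{proof}

Let $D_if=(f-e^{-\alpha_i}s_if)/(1-e^{-\alpha_i})$ be the Demazure operators on $\Z[P]$. The operators $\bar D_i=D_i-1$ satisfy the braid relations. Together with the elements of length zero they define $\bar D_w$ for $w\in\widetilde W$. For a finite lower set $\Sigma'$ put $D_{\Sigma'}=\sum_{w\in\Sigma'}\bar D_w$. If $\Sigma'\subset\Wa$, then $D_{\Sigma'}e^\La$ is the character of $\bigcup_{w\in\Sigma'}B_w(\La)$, see \cite{K2,Li1}.

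From $\bar D_i^2=-\bar D_i$ we get $D_iD_\Sigma=D_{\Sigma\cup s_i\Sigma}$ and $D_\Sigma D_i=D_{\Sigma\cup\Sigma s_i}$. So $D_\Sigma$ commutes with all $D_i$. These central elements are familiar from Hecke algebras in characteristic $p$, see \cite{Ol}.

\begin{prop}\label{card}
For every dominant $\La$ of level $c\geq1$ we have $|B(\La;\mu)|=d(c,\mu)$.
\end{prop}
\begin{proof}
Let $R=\Z[P\cap E_0]^{W_0}$. Then $\Z[P\cap E_c]$ is a torsion-free $R$-module of rank $|W_0|$, on which all the operators above are $R$-linear. For $i\ne0$ we have $D_iD_\Sigma e^{c\La_0}=D_\Sigma e^{c\La_0}$. Hence $D_\Sigma e^{c\La_0}=\chi e^{c\La_0}$ with $\chi\in R$. Since $D_\Sigma-\chi$ commutes with the $D_i$, it kills the characters of all the $B_w(c\La_0)$.

We claim that these characters span an $R$-module of rank $|W_0|$. Choose a regular $\nu$ with $t_\nu\in\Wa$. For $u\in W_0$ put $g_u=e^{-c\La_0}\ch B_{t_{u\nu}}(c\La_0)$. The weights of a Demazure module lie in the convex hull of the extremal weights that it contains. So $g_u$ is supported in the convex hull of $cW_0\nu$, and $e^{cv\nu}$ occurs in $g_u$ exactly when $t_{v\nu}W_0\le t_{u\nu}W_0$. The matrix of these coefficients, indexed by $u,v\in W_0$, is thus triangular with nonzero diagonal. Its determinant is the coefficient of $e^{|W_0|c\nu}$ in $\det(v^{-1}g_u)_{u,v}$. Hence $\det(v^{-1}g_u)\neq0$, and the $g_u$ are linearly independent over $R$.

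It follows that $D_\Sigma$ is multiplication by $\chi$ on $\Z[P\cap E_c]$. Therefore
\[\ch B(\La;\mu)=\tau^{-1}D_\Sigma e^\La=\chi e^{\La^\circ},\]
and $|B(\La;\mu)|=|B(c\La_0;\mu)|$. The last number is $d(c,\mu)$ by definition if $G$ is split, and by the case $Y=\{0\}$ of \eqref{zhu} if $G$ is ramified.
\end{proof}

\section{Some properties of polarized modules}\label{polar}

\subsection{Lattices}\label{lattices}
We extend scalars to $\R(\!(z)\!)$, where $z^2=q$, and order this field so that $z$ is a positive infinitesimal. Let $\psi$ be the anti-involution of $U$ with
\[\psi(t_i)=t_i,\qquad\psi(e_i)=q_i^{-1}t_i^{-1}f_i,\qquad\psi(f_i)=q_i^{-1}t_ie_i.\]
A symmetric bilinear form on a module is \emph{contravariant} if $(xv,v')=(v,\psi(x)v')$. We call an integrable module $N$ \emph{polarized} if it has a contravariant form with an orthonormal basis of weight vectors. The modules $V(\La)$ are polarized, and so are tensor products of polarized modules \cite{K1,KMN2}. We only use finite-dimensional polarized modules $M$, the $V(\La)$, and the products $V(\La)\otimes M$.

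Let $L(N)=\{v\mid(v,v)\in\R[[z]]\}$, and let $\bar N=L(N)/zL(N)$. This is a Euclidean space. For $N=V(\La)$ the lattice $L(N)$ is the usual crystal lattice, and $B(\La)$ is an orthonormal basis of $\bar N$.

For each $i$, the module $N$ is an orthogonal sum of $i$-strings. Each has a basis $f_i^{(\ve)}v$, where $e_iv=0$ and $(v,v)=1$. We say that $f_i^{(\ve)}v$ has \emph{type} $(\ve,\vp)$, where $\ve+\vp=\pair{h_i}{\wt v}$. These vectors reduce to an orthonormal basis of $\bar N$. In particular the Kashiwara operators preserve $L(N)$ and act on $\bar N$.

A nonzero vector of $\bar N$ is \emph{$i$-pure} if it is a combination of basis vectors of one type, which we then denote by $(\ve_i,\vp_i)$. The tensor product rule is a statement about $U_q(\mathfrak{sl}_2)$, so it holds for $i$-pure vectors.

\subsection{Braid operators}
Let $T_i$ be Lusztig's operator $T'_{i,1}$. By \cite[5.2.2]{Lu}, it acts on a string vector of type $(\ve,\vp)$ by
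\begin{equation}\label{T}
T_if_i^{(\ve)}v=(-1)^\ve q_i^{\ve(\vp+1)}f_i^{(\vp)}v.
\end{equation}
The $T_i$ satisfy the braid relations, so they define $T_w$ for $w\in\Wa$. There are algebra automorphisms $T_i$ with $T_i(xv)=T_i(x)T_i(v)$, and $T_w(e_i)\in U^+$ if $ws_i>w$. See \cite[Chapters 37, 39, 40]{Lu}. The next lemma is in the spirit of \cite{Sa}.

\begin{lem}\label{Y}
The operator $Y_{i,a}=e_i^{(a)}T_i$ preserves $L(N)$. It sends an $i$-pure vector $x\in\bar N$ to $\te_i^a\tf_i^{\max}x$ if $\ve_i(x)=0$, and to $0$ otherwise.
\end{lem}
\begin{proof}
It kills $f_i^{(\ve)}v$ if $a>\vp$. Otherwise it sends this vector to
\[(-1)^\ve q_i^{\ve(\vp+1)}\genfrac[]{0pt}{}{\ve+a}{a}_if_i^{(\vp-a)}v.\]
The coefficient is $1$ if $\ve=0$. In general its order in $q_i$ is $\ve(\vp+1-a)\ge\ve$.
\end{proof}

Let $x\in\bar N$ have weight $\nu$, and put $m=\pair{h_i}\nu$. Let $S_ix=\tf_i^mx$ if $m\ge0$, and $S_ix=\te_i^{-m}x$ if $m\le0$. Then $S_i$ is an isometric involution. Call $x$ \emph{$i$-extremal} if $\te_ix=0$ or $\tf_ix=0$.

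We say that $x$ \emph{passes along} a word $(i_1,\dots,i_l)$ if $S_{i_{j-1}}\cdots S_{i_1}x$ is $i_j$-extremal for every $j$. We identify the word with the gallery $\mathbf a,\ s_{i_1}\mathbf a,\ s_{i_1}s_{i_2}\mathbf a,\dots$, and say that $x$ \emph{reaches} the alcoves of this gallery. The vector $x$ is \emph{extremal} if it passes along all words.

\begin{lem}\label{convex}
If $x$ reaches alcoves on both sides of every wall, then $x$ is extremal.
\end{lem}
\begin{proof}
On the weight space of weight $\nu$, multiply $T_i$ by $(-q_i)^{\min(0,\pair{h_i}\nu)}$. Along a reduced word, the product of these factors depends only on the inversion set. So the rescaled operators still satisfy the braid relations. By \eqref{T} they preserve $L(N)$. They induce $S_ip_i$ on $\bar N$, where $p_i$ is the orthogonal projection of each weight space onto its $i$-extremal vectors.

A vector passes along a word exactly when the corresponding product of the $S_ip_i$ preserves its length. Passing is therefore preserved by braid moves. It is also preserved by deleting two equal adjacent letters, as $S_i^2=1$. By Tits' solution of the word problem, a vector that reaches an alcove passes along every minimal gallery to that alcove.

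Now let $x$ pass along a gallery ending at $C$, with resulting vector $x'$, and let $i\in I$. Choose a reached alcove $C'$ on the other side of the wall of type $i$ of $C$. Going back to $\mathbf a$ and then on to $C'$, we see that $x'$ passes along the word of some gallery from $C$ to $C'$. There is a minimal gallery from $C$ to $C'$ whose word begins with $i$. Hence $x'$ is $i$-extremal.
\end{proof}

\subsection{Singular vectors}\label{singular}
Let $\La^\circ$ be dominant, let $M$ be polarized and finite-dimensional, and put $N=V(\La^\circ)\otimes M$. For $\beta\in\sum\Z_{\ge0}\alpha_i$, let $V_\beta\subset V(\La^\circ)$ be the span of the vectors $f_{i_1}\cdots f_{i_l}u_{\La^\circ}$ with $\sum\alpha_{i_j}=\beta$ in the affine root lattice. Then $U$ acts on $\prod_\beta V_\beta\otimes M$, and this product is paired contravariantly with $N$.

For fixed $i$, grouping the $\beta$ modulo $\alpha_i$ writes this product as a product of finite-dimensional $U_{q_i}(\mathfrak{sl}_2)$-modules. So $\te_i$ and $\tf_i$ act on it. They preserve the $z$-adic completion $\hat L(N)$ of $L(N)$, which consists of the sums whose components lie in $L(N)$ and tend to $0$.

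A weight vector $\sigma\in\hat L(N)$ is \emph{singular} if it is killed by all $\te_i$, or equivalently by all $e_i$. If $\sigma\ne0$ is singular of weight $\La$, then $\La$ is dominant and $f_i^{\pair{h_i}\La+1}\sigma=0$. Hence there is a $U$-linear map
\[\Phi_\sigma:V(\La)\to\textstyle\prod_\beta V_\beta\otimes M,\qquad u_\La\mapsto\sigma.\]
It commutes with the Kashiwara operators. Therefore it maps $L(V(\La))$ into $\hat L(N)$, and it induces a map $\bar\Phi_\sigma:B(\La)\to\bar N$ commuting with them.

Put $n_i=\pair{h_i}{\La^\circ}$. For a weight $\nu$ of $M$, let $K_i=\{v\in M_\nu\mid e_i^{n_i+1}v=0\}$. Its reduction $\bar K_i\subset\bar M_\nu$ is spanned by the $i$-pure vectors with $\ve_i\le n_i$. The following lemma is essentially due to Date, Jimbo and Okado \cite{DJO}.

\begin{lem}\label{DJO}
If $v\in L(M)\cap\bigcap_iK_i$, then there is a singular vector $\sigma\in\hat L(N)$ with $\sigma\equiv u_{\La^\circ}\otimes v$ modulo $z$.
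\end{lem}
\begin{proof}
The graded dual of $V(\La^\circ)$ is $U^+/\sum U^+e_i^{n_i+1}$ as a $U^+$-module. So there is a unique formal sum $\sigma=\sum\sigma_\beta$ that is killed by all $e_i$ and has $\sigma_0=u_{\La^\circ}\otimes v$. We estimate the $z$-adic valuations of the $\sigma_\beta$.

Let $\beta\ne0$. Every element of $B(\La^\circ)$ in $\bar V_\beta$ has $\ve_i>0$ for some $i$. So for some $i$, the component of $\sigma_\beta$ in $f_iV(\La^\circ)\otimes M$ has the same valuation as $\sigma_\beta$. Decompose $V(\La^\circ)$ into $i$-strings. The part of $\sigma$ belonging to one string has the form $\sum_{a\le\dim M}f_i^{(a)}y\otimes v_a$, and it is killed by $\te_i$. By the tensor product rule, its leading term in $z$ lies in $y\otimes\bar M$. So each nonzero $v_a$ with $a\ge1$ has larger valuation than $v_0$.

Thus the valuation of a nonzero $\sigma_\beta$ exceeds that of some $\sigma_{\beta-a\alpha_i}$ with $1\le a\le\dim M$. By induction on $\beta$, these valuations are positive for $\beta\neq0$ and tend to infinity.
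\end{proof}

\begin{lem}\label{lift}
If $|I|\ge3$, then every $\theta\in\bigcap_i\bar K_i$ lifts to $L(M)\cap\bigcap_iK_i$.
\end{lem}
\begin{proof}
We reduce to rank two, as in \cite[\S2.4]{KMN1}. Put $L=L(M)_\nu$ and $L_i=K_i\cap L$. Any two nodes $i,j$ span a diagram of finite type. For the corresponding subalgebra, $M$ is an orthogonal sum of simple modules, and $L(M)$ is the sum of their crystal lattices. By \cite[Theorem 7]{K1}, the spaces $f_i^{n_i+1}M$ and $f_j^{n_j+1}M$ are spanned by subsets of the canonical basis. Their orthogonal complements in $M_\nu$ are $K_i$ and $K_j$. So $L_i$ and $L_j$ are spanned by subsets of one basis of $L$, which is orthonormal modulo $z$.

Hence $L_i+L_j$ is a direct summand of $L$, and the orthogonal projections onto $\bar K_i$ and $\bar K_j$ commute. Choose a basis of $\bar M_\nu$ such that each $\bar K_i$ is spanned by a subset of it.

Suppose that a lift $v$ of $\theta$ satisfies $v\in L_i+z^mr_i$, with $r_i\in L$, for all $i$. For $m=1$ any lift does. Then $z^m(r_i-r_j)\in L_i+L_j$, so $\bar r_i-\bar r_j\in\bar K_i+\bar K_j$. Thus $\bar r_i$ and $\bar r_j$ have the same coordinate at each basis vector outside $\bar K_i\cup\bar K_j$. So there is $r\in L$ with $\bar r-\bar r_i\in\bar K_i$ for all $i$. Then $v-z^mr\in L_i+z^{m+1}L$ for all $i$. Repeat this and pass to the limit.
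\end{proof}

\subsection{Kirillov--Reshetikhin modules}\label{KR}
We take $M^{r,s}$ to be the simple module given by the fusion construction, see \cite[\S3]{OS} and \cite[\S2.5]{NS}. The case where $\g$ has type $A_{2n}^{(2)}$ and $r=n$ will be called the \emph{odd case}. We use the following known facts.
\begin{enumerate}
\item[(KR1)] The weights of $M^{r,s}$ lie in the convex hull of $W_0s\varpi_r$. The weight $s\varpi_r$ has multiplicity one. There is a contravariant form, defined over $\Q(q)$, and a vector $u$ of this weight with $(u,u)=1$. The form takes values in $\Z(\!(q)\!)$ on the vectors obtained from $u$ by applying the $e_i$ and $f_i$. See \cite[\S3.4]{KMN2}, \cite[\S3]{OS} and \cite[\S\S2.5--2.6]{NS}.
\item[(KR2)] Outside the odd case, the weights $s\varpi_r-a\alpha_r$ with $0\le a\le s$ have multiplicity one. Indeed they form a KR module of type $A_1^{(1)}$. In the odd case, the restriction of $M^{n,s}$ to type $C_n$ is the sum of the simple modules indexed by the partitions contained in $(s^n)$, each taken once. See \cite{H2,OS}.
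\item[(KR3)] We have $\dim M_{c,\mu}\le d(c,\mu)$. Both sides are multiplicative in $\mu$ by \cite[Theorem C]{FL}, so it suffices to treat fundamental $\mu$. In untwisted type, the specialization of $M^{r,ck_r}$ at $q=1$ is a quotient of the module defined by generators and relations in \cite{Ch}. That module is the Demazure module of dimension $d(c,\mu)$, by \cite[Theorem B]{FL}. A twisted KR module has the same dimension as the corresponding untwisted KR module for $H$, by \cite{H2}.
\end{enumerate}

In \S\ref{positive} we prove the following.

\begin{prop}\label{pos}
The form on $M^{r,s}$ is positive definite.
\end{prop}

Positive elements of $\Q(q)$ are squares in $\R(\!(z)\!)$, so $M^{r,s}$ is polarized. Let $B^{r,s}$ be the set of nonzero vectors of $\bar M^{r,s}$ obtained from $u$ by Kashiwara operators, taken up to sign.

\begin{lem}\label{B}
The set $B^{r,s}$ is orthonormal, and its elements are $i$-pure for all $i$. In particular it is a crystal with at most $\dim M^{r,s}$ elements.
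\end{lem}
\begin{proof}
We argue as in \cite[\S2.6]{KMN2}. Let $M_\Z$ be the $\Z(\!(q)\!)$-span of the vectors in (KR1). Nonzero quantum integers are units in $\Z(\!(q)\!)$. So $M_\Z$ is stable under the Kashiwara operators, and under taking the component of a given type $(\ve,\vp)$. The image of $M_\Z\cap L(M^{r,s})$ in $\bar M^{r,s}$ is a group on which the form is integral and positive definite. A vector of length one in this group has only one nonzero component, so it is pure. Its images under $\te_i$ and $\tf_i$ have length $0$ or $1$. Finally, two vectors of length one in this group are orthogonal or equal up to sign.
\end{proof}

We define $B_{c,\mu}$ as the tensor product of the crystals $B^{r_j,ck_{r_j}}$. It is an orthonormal family, up to signs, in $\bar M_{c,\mu}$. We do not yet know that it spans. From now on we ignore signs of crystal elements.

\section{Proofs I: extremal vectors}\label{PfI}

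Fix a dominant $\La$ of level $c$. For a vertex $\la$ put $m_\la=u_{\La^\circ}\otimes u_\la$. This section proves the following statement.

\begin{prop}\label{key}
There is a singular vector $\sigma\in\hat L(V(\La^\circ)\otimes M_{c,\mu})$ of weight $\La$ such that $\bar\Phi_\sigma$ maps $B(\La)$ into $B(\La^\circ)\otimes B_{c,\mu}$ and sends $u_{w_\la\La}$ to $m_\la$ for every vertex $\la$.
\end{prop}

\subsection{Crossing a wall}\label{cross}
Until \S\ref{general} we assume that $\mu$ is fundamental. Thus $M=M_{c,\mu}=M^{r,s}$ with $s=ck_r$. Let $\Pi\subset E_0$ be the convex hull of the vertices.

Let $y\in B(\La^\circ)$ be extremal and let $b\in\bar M$ be $i$-pure. In each of the following cases, the tensor product rule shows that $y\otimes b$ is $i$-extremal and computes its image under $S_i$.
\begin{enumerate}
\item[(D)] Both $y$ and $b$ are killed by $\te_i$, or both are killed by $\tf_i$. Then $S_i(y\otimes b)=S_iy\otimes S_ib$.
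\item[(N1)] $\ve_i(y)=0$, $\vp_i(b)=0$ and $\ve_i(b)\ge\vp_i(y)$. Then $S_i(y\otimes b)=y\otimes b'$, where $b'$ is the element of the string of $b$ with $\ve_i(b')=\vp_i(y)$.
\item[(N2)] $\ve_i(y)=0$ and $\ve_i(b)=\vp_i(y)$. Then $S_i(y\otimes b)=y\otimes\tf_i^{\max}b$.
\end{enumerate}

We shall move $m_\la$ along galleries in $E_c$ using only these steps. Suppose that we have arrived at the alcove $C=w\mathbf a$ with the vector $y\otimes b$. We record
\[\eta=w(\wt y)\in E_c,\qquad\nu=w(\wt b)\in\Pi.\]
Then $\eta+\nu=\La^\circ+\la$ throughout. The wall of type $i$ of $C$ is defined by the coroot $h=wh_i$, which is positive on $C$. We have $\pair h\eta=\pair{h_i}{\wt y}$ and $\pair h\nu=\pair{h_i}{\wt b}$. A step (D) leaves $\eta$ and $\nu$ unchanged. A step (N1) or (N2) reflects $\eta$ in the wall.

Fix a $W_0$-invariant inner product on $E_0$. We use the following criterion.
\begin{enumerate}
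\item[($*$)] Let $\gamma\in E_0$, and suppose that $\nu$ maximizes $(\gamma,\cdot)$ on $\Pi$. Suppose that a wall of $C$ is defined by a coroot $h$, of either sign on $C$, with $\pair h\gamma>0$ and $\pair h\eta\ge0$. Then (D) applies to this wall.
\end{enumerate}
Indeed, let $\beta$ be the root of $h$. The Kashiwara operator in the direction of $\beta$ kills $b$ because $\nu+\beta\notin\Pi$. It kills $y$ because $y$ is extremal and $\pair h\eta\geq0$.

Let $p$ be a general point of $\mathbf a$. Then the segments below avoid the intersections of walls, and so they define galleries.

\begin{lem}\label{ray}
If the vertex $\la$ maximizes $(\gamma,\cdot)$ on $\Pi$, then $m_\la$ passes along the ray $p-\R_{\ge0}\gamma$, by steps (D).
\end{lem}
\begin{proof}
A wall crossed by the ray has a coroot $h$ with $\pair h\gamma>0$ and $\pair hp>0$. Then $\pair h{\La^\circ}\ge0$, and ($*$) applies.
\end{proof}

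\subsection{Moving along an edge}

\begin{lem}\label{edge}
Let $[\la,\la']$ be an edge of $\Pi$. Then $m_\la$ passes along a gallery from $\mathbf a$ to $\mathbf a+\la-\la'$, and the resulting vector is $m_{\la'}$.
\end{lem}
\begin{proof}
The edge is conjugate under $W_0$ to $[s\varpi_r,s\varpi_r-s\alpha_r]$. Let $\gamma$ be the corresponding conjugate of $\sum_{j\ne0,r}\varpi_j$. Then $(\gamma,\cdot)$ is maximal on $\Pi$ along the edge. The only roots orthogonal to $\gamma$ are those proportional to $\la-\la'$. We call their walls \emph{transverse}. For large $\ell$, we follow the broken line
\[p\ \longrightarrow\ p-\ell\gamma\ \longrightarrow\ p-\ell\gamma+\la-\la'\ \longrightarrow\ p+\la-\la'.\]
We claim that the transverse walls are crossed by steps (N1) or (N2), and all other walls by steps (D). Under such steps $\nu$ stays on the edge.

The first segment is covered by Lemma \ref{ray}. Consider the second. The transverse walls that it meets do not depend on $\ell$, so $\eta$ stays in a finite set independent of $\ell$. Any other wall that it meets contains a point $p'-\ell\gamma$ with $p'\in[p,p+\la-\la']$. Choose its coroot $h$ with $\pair h\gamma>0$. Then
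\[\pair h\eta=\pair h{\eta-p'}+\ell\pair h\gamma.\]
The coroots have only finitely many restrictions to $E_0$, so this is positive for large $\ell$. Hence ($*$) applies.

We turn to the transverse walls. The odd case is treated in \S\ref{odd}, so we exclude it here. By (KR2), the weight spaces along the edge form a single string of length $s$. Consider the transverse coroots with $\pair h\la=-s$. They are congruent modulo $k_rK$, so on $E_c$ consecutive ones differ by $s$. Each decreases by $2s$ along the segment. So we meet exactly two transverse walls, with coroots $h'$ and $h''=h'+k_rK$. Moreover $a=\pair{h'}{\La^\circ}$ lies in $[0,s]$.

At the first wall, $\vp_i(y)=a$ and $b$ has type $(s,0)$. So (N1) applies. Afterwards $\pair{h'}\eta=-a$ and $\pair{h'}\nu=2a-s$. At the second wall we therefore have $\vp_i(y)=\pair{h''}\eta=s-a$, and $b$ has type $(s-a,a)$. So (N2) applies.

In all cases, the product of the reflections in the transverse walls that were crossed is the translation of $E_c$ by $\la-\la'$. At the end of the second segment we thus have $\eta=\La^\circ+\la-\la'$ and $\nu=\la'$. This $\eta$ lies in the closure of $\mathbf a+\la-\la'$, so ($*$) applies along the third segment.

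At the end of the path, $w$ is the translation by $\la-\la'$. So $y$ is extremal of weight $\La^\circ$, and $b$ has weight $\la'$. Hence $y\otimes b=m_{\la'}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key} for fundamental $\mu$]
Any two vertices are joined by a chain of edges. By Lemmas \ref{edge} and \ref{ray}, the alcoves reached by $m_\la$ therefore cover a ray in each regular direction. By Lemma \ref{convex}, $m_\la$ is extremal. Moreover all the $m_\la$ are obtained from each other by the operators $S_i$.

The weight of $m_\la$ is conjugate to $\La$. Applying the $S_i$, we obtain an element of $B(\La^\circ)\otimes B^{r,s}$ of weight $\La$ that is killed by all $\te_i$. It has the form $u_{\La^\circ}\otimes\theta$ with $\ve_i(\theta)\le n_i$, in the notation of \S\ref{singular}.

We claim that $\theta$ lifts to $L(M)\cap\bigcap K_i$. For $|I|\ge3$ this is Lemma \ref{lift}. In type $A_1^{(1)}$ it is clear, since the weight spaces are one-dimensional. In type $A_2^{(2)}$, the weight of $\theta$ is $0$. By Lemma \ref{oddlem}, $\bar M_0$ has a basis of pure vectors with $\ve_0+2\ve_1=c=n_0+2n_1$. Each of them lies in $\bar K_0$ or in $\bar K_1$. Hence
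\[\dim(K_0\cap K_1)\ge\dim K_0+\dim K_1-\dim M_0=\dim(\bar K_0\cap\bar K_1),\]
which proves the claim.

Lemma \ref{DJO} now gives a singular vector $\sigma\equiv u_{\La^\circ}\otimes\theta$. The map $\bar\Phi_\sigma$ commutes with the Kashiwara operators, and hence with the $S_i$. So it has the required properties.
\end{proof}

\subsection{General coweights}\label{general}
We use induction on the number of factors. Write $M_{c,\mu}=M_1\otimes M_2$, corresponding to $\mu=\mu_1+\mu_2$ and $\tau=\tau_1\tau_2$. Put $\La^1=\tau_1\La^\circ$. By induction we have singular vectors $\sigma_1\in\hat L(V(\La^\circ)\otimes M_1)$ of weight $\La^1$ and $\sigma_2\in\hat L(V(\La^1)\otimes M_2)$ of weight $\La$.

The map $\Phi_{\sigma_1}\otimes1$ is $U$-linear on $V(\La^1)\otimes M_2$, so it commutes with the Kashiwara operators. It preserves the lattices, so it extends by continuity to their completions. Hence $\sigma=(\Phi_{\sigma_1}\otimes1)\sigma_2$ is singular, and $\bar\Phi_\sigma=(\bar\Phi_{\sigma_1}\otimes1)\bar\Phi_{\sigma_2}$.

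A vertex has the form $\la=\la_1+\la_2$, where $\la_j$ is a vertex for $\mu_j$ and both lie in one closed Weyl chamber. Let $w$ be the shortest element with $w\La^1=\La^\circ+\la_1$. Then $m_\la=(\bar\Phi_{\sigma_1}\otimes1)(u_{w\La^1}\otimes u_{\la_2})$. By \eqref{inv}, every positive coroot $h$ with $w^{-1}h<0$ has $\pair h{\la_1}<0$, and therefore $\pair h{\la_2}\le0$. So $u_{w\La^1}\otimes u_{\la_2}$ is obtained from $u_{\La^1}\otimes u_{w^{-1}\la_2}$ by steps (D) along a reduced word. It is thus the image under $\bar\Phi_{\sigma_2}$ of an extremal element of $B(\La)$. Comparing weights, this element is $u_{w_\la\La}$. This completes the proof of Proposition \ref{key}.\qed

\section{Proofs II: the image of the Demazure crystals}\label{PfII}

Write $M=M_{c,\mu}$ and $B=B_{c,\mu}$. Let $\sigma$ be as in Proposition \ref{key}, and put $\Phi=\Phi_\sigma$ and $\phi_\La=\bar\Phi_\sigma$.

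\subsection{Proof of Theorem \ref{MainI}}
The map $\phi_\La$ is injective. Indeed, suppose that $\phi_\La(x)=\phi_\La(x')$. A sequence of operators $\te_i$ that takes $x$ to $u_\La$ then takes $x'$ to a highest weight element, that is, to $u_\La$. So $x=x'$.

We first prove (ii). Put $w=w_\la$ and
\[E=e_{i_1}^{(a_1)}\,T_{i_1}(e_{i_2}^{(a_2)})\cdots T_{i_1}\cdots T_{i_{l-1}}(e_{i_l}^{(a_l)})\in U^+.\]
On every integrable module we have
\begin{equation}\label{PBW}
ET_w=Y_{i_1,a_1}\cdots Y_{i_l,a_l}.
\end{equation}

Apply this to $u_\La$. By \eqref{T}, the vector $v=T_wu_\La$ lies in the lattice and reduces to $u_{w\La}$. By \eqref{dem} we have $x_l=u_\La$, and by definition $x_{j-1}=\te_{i_j}^{a_j}\tf_{i_j}^{\max}x_j$ with $\ve_{i_j}(x_j)=0$. So Lemma \ref{Y} shows that $Ev$ lies in the lattice and reduces to $x$.

Next apply \eqref{PBW} to $u_{w^{-1}\la}\in M$. By \eqref{inv}, each factor $T_i$ of $T_w$ is applied to the top vector of an $i$-string. By \eqref{T}, the vector $v'=T_wu_{w^{-1}\la}$ therefore reduces to $u_\la$. By Lemma \ref{Y}, $Ev'$ lies in $L(M)$. Its reduction $b$ is either $0$ or the element of $B$ displayed in (ii).

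We compare the two. Since $e_iu_{\La^\circ}=0$, we have $E(u_{\La^\circ}\otimes v')=u_{\La^\circ}\otimes Ev'$. The element $\psi(E)E$ has degree zero for the affine root lattice, and extremal weights have multiplicity one. So $\psi(E)Ev$ is a multiple of $v$. Therefore
\[\bigl(\Phi(Ev),\,u_{\La^\circ}\otimes Ev'\bigr)=\bigl(\Phi(\psi(E)Ev),\,u_{\La^\circ}\otimes v'\bigr)=\frac{(Ev,Ev)}{(v,v)}\bigl(\Phi(v),\,u_{\La^\circ}\otimes v'\bigr).\]
By Proposition \ref{key}, the right side is $\pm1$ modulo $z$. The left side reduces to $(\phi_\La(x),u_{\La^\circ}\otimes b)$. As $B(\La^\circ)\otimes B$ is orthonormal, we conclude that $b\ne0$ and $\phi_\La(x)=u_{\La^\circ}\otimes b$. This is (ii).

In particular, $\phi_\La$ maps $B(\La;\mu)$ injectively into $u_{\La^\circ}\otimes B$. By Proposition \ref{card}, Lemma \ref{B} and (KR3),
\[d(c,\mu)=|B(\La;\mu)|\le|B|\le\dim M\le d(c,\mu).\]
So equality holds everywhere. This proves (i). It also shows that $B$ spans $\bar M$, so that $\pm B$ is a crystal pseudobase.

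If $y\ne u_{\La^\circ}$, choose $i$ with $\ve_i(y)>0$. Then the first factor of $\te_i^{\max}(y\otimes b)$ is $\te_i^{\max}y$. So every element of $B(\La^\circ)\otimes B$ is connected to $u_{\La^\circ}\otimes B$, and $\phi_\La$ is surjective. It is the only isomorphism, because $B(\La)$ is generated by its unique highest weight element.\qed

\subsection{Proof of Theorem \ref{MainII}}
Define a map $\Psi$ from $M$ to the product of the graded pieces of $V(\La)$ by
\[(\Psi(v'),v)=(u_{\La^\circ}\otimes v',\Phi(v))\qquad(v\in V(\La)).\]
It is $U^+$-linear and shifts weights by $\La^\circ$. Let $F^j$ be the space of $v'\in M$ such that $\Psi(v')$ has no component of degree less than $j$. Taking the component of degree $j$ embeds $\operatorname{gr}_FM$ into $V(\La)$ as a graded $U^+$-submodule.

Let $\la$ be a vertex. The affine weights of the components of $\Psi(u_\la)$ differ from that of $u_{w_\la\La}$ by multiples of $\delta$. Adding a positive multiple of $\delta$ to an extremal weight never gives a weight of $V(\La)$. The component along $u_{w_\la\La}$ is nonzero by Proposition \ref{key}, so it is the component of lowest degree. Hence the image of $\operatorname{gr}_FM$ contains $V(\La;\mu)$. Since $\dim V(\La;\mu)=\dim M$, the image equals $V(\La;\mu)$ and the filtration ends at $0$.\qed

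\subsection{Proof of Corollary \ref{cor}}
If $\pair{h_i}{\La^\circ}=0$, then $\te_i$ and $\tf_i$ act on $u_{\La^\circ}\otimes B$ through the second factor. This gives (a).

For a subset $Z$ of a crystal, put $F_iZ=\bigcup_a\tf_i^aZ\setminus\{0\}$. Let $Z=B_w(\La^\circ)$. Then $(F_iZ)\otimes B$ is a union of $i$-strings. The top $y\otimes b$ of such a string has $\ve_i(y)=0$, so $y\in Z$. Hence $(F_iZ)\otimes B=F_i(Z\otimes B)$. Now (b) follows from Theorem \ref{MainI}(i) and \eqref{dem}, by induction on $w$.

For (c), note first that every $s_i$ lies in $\Adm(\mu)^\circ$. Otherwise all the $\tau^{-1}t_\nu$ with $\nu\in W_0\bar\mu$ would fix $\La_i$, whereas the weights $t_\nu\La_i$ are distinct. If $\ve_i(b_\La)<\pair{h_i}{\La^\circ}$, then $\tf_i(u_{\La^\circ}\otimes b_\La)$ is nonzero and lies outside $u_{\La^\circ}\otimes B$. This contradicts Theorem \ref{MainI}(i). So $\ve_i(b_\La)=\pair{h_i}{\La^\circ}$, and hence $\vp_i(b_\La)=\pair{h_i}\La$.

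The crystal $B\otimes B$ is connected, by Theorem \ref{MainI}(i) for $2\mu$. By \cite[\S4]{KMN1} it has an energy function $\mathsf H$. This function is constant along $i$-arrows for $i\ne0$. It increases by one when $\te_0$ acts on the first factor, and decreases by one when $\te_0$ acts on the second.

Now raise $u_{\La^\circ}\otimes b$ to $u_{\La^\circ}\otimes b_\La$ by operators $\te_i$. They all act on the second factor. Since $\vp_i(b_{\La^\circ})=\vp_i(u_{\La^\circ})$, the same operators raise $b_{\La^\circ}\otimes b$ to $b_{\La^\circ}\otimes b_\La$, again through the second factor. Counting the operators $\te_0$ gives (c).\qed

\section{Appendix I: the ramified odd unitary groups}\label{odd}

Let $\g$ have type $A_{2n}^{(2)}$ with $n\geq1$, and let $M=M^{n,c}$. We use coordinates on $E_0$ in which $\Pi=[-c,c]^n$ and
\[\alpha_0=-\epsilon_1,\qquad\alpha_n=2\epsilon_n,\qquad\pair{h_0}\nu=-2\nu_1,\qquad\pair{h_n}\nu=\nu_n.\]
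Here $q_0=q$ and $q_n=q^4$. For $0\le j\le c$, let $M[j]\subset M$ be the simple summand of type $C_n$ with highest weight $(c^{n-1},j)$.

Let $\nu$ be a weight on an edge of $\Pi$, and let $l$ be its coordinate along the edge. By (KR2), $\nu$ occurs once in each $M[j]$ with $j\ge|l|$ and $j\equiv l\bmod2$, and in no other summand. This gives an orthonormal basis $b_{j,\nu}$ of $\bar M_\nu$. If the edge is parallel to $\epsilon_n$, then $b_{j,\nu}$ is $n$-pure with $\ve_n+\vp_n=j$.

\begin{lem}\label{oddlem}
If the edge is parallel to $\epsilon_1$, then $b_{j,\nu}$ is $0$-pure and $\min(\ve_0,\vp_0)=c-j$.
\end{lem}
\begin{proof}
The operators $S_2,\dots,S_n$ commute with $\te_0,\tf_0$ and preserve $j$. So we may assume that $\nu=(l,c,\dots,c)$. Let $w=s_1\cdots s_{n-1}$, $E=T_w(e_n)$ and $F=T_w(f_n)$. These elements do not involve the node $0$, so $[E,f_0]=[F,e_0]=0$.

By \eqref{T}, $T_w$ maps the lattice of weight $(c,\dots,c,l)$ onto that of weight $(l,c,\dots,c)$. So the $b_{j,\nu}$ lift to vectors $v_{j,l}=F^{((j-l)/2)}v_{j,j}\in M[j]$, on which $E$ and $F$ act by the standard formulas with parameter $q^4$.

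By the Serre relations, $e_0$ and $f_0$ are, up to Cartan factors, components of tensor operators for the vector representation of type $C_n$. So they change a partition by one box, and
\begin{align*}
f_0v_{j,l}&=A_{j,l}\,v_{j+1,l+1}+A'_{j,l}\,v_{j-1,l+1},\\
e_0v_{j,l}&=C_{j,l}\,v_{j+1,l-1}+C'_{j,l}\,v_{j-1,l-1}.
\end{align*}

Let $\val$ be the order in $q$. On a string vector of type $(\ve,\vp)$, the operators $f_0$ and $e_0$ have coefficients $[\ve+1]$ and $[\vp+1]$, unless they act by zero. The $0$-strings stay in the range $|l|\le c$. Hence $\val A_{j,j}\ge-(c+j)$ and $\val C_{j,-j}\ge-(c+j)$.

Apply $E^{(a)}$ with $a=(j-l)/2$ to the first equation. This gives
\[A_{j,l}=A_{j,j}\genfrac[]{0pt}{}{j}{a}_n\Big/\genfrac[]{0pt}{}{j+1}{a}_n,\qquad\text{so}\qquad\val A_{j,l}\ge-(c+j)+4a=-(c-j+2l).\]
In the same way, using $F$, we get $\val C_{j,l}\ge-(c-j-2l)$. By contravariance,
\[\val A'_{j,l}=-1-2l+\val C_{j-1,l+1}\ge-(c-j).\]
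So $f_0v_{j,l}$ has order at least $-(c-j+2\max(l,0))$. Therefore each pure component of $b_{j,\nu}$ has $\vp_0=0$ or $\ve_0\le c-j+2\max(l,0)$. Since $\ve_0-\vp_0=2l$, it has $\min(\ve_0,\vp_0)\le c-j$ in both cases.

The weight multiplicities on the edge are $\lfloor(c-|l|)/2\rfloor+1$. So the $0$-strings have lengths $2c,2c-4,\dots$, each occurring once. On $\bar M_\nu$ the number $\min(\ve_0,\vp_0)$ thus takes each of the values $c-|l|,c-|l|-2,\dots$ exactly once. These are the numbers $c-j$. As the $b_{j,\nu}$ are orthogonal, the lemma follows by descending induction on $j$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{edge} in the odd case]
We keep track of the label $j$ of the second factor $b$. The steps (D) preserve $j$. For $i\ne0$ this is clear. For $i=0$, the edge containing $\wt b$ is parallel to some $\epsilon_m$ with $m\ge2$. Then $j$ is the length of the $n$-string through $S_{n-1}\cdots S_mb$, and $S_0$ commutes with all the operators involved.

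The second segment meets four transverse walls, alternately of types $n$ and $0$. The statement is symmetric in $\la$ and $\la'$, so we may assume that the first wall has type $n$. Let $h$ be its coroot, with $\pair h\la=-c$. Then $a=\pair h{\La^\circ}$ lies in $[0,c/2]$. The table shows the situation just before each crossing.
\[
\begin{array}{c|c|c|c|c|c|c}
\text{coroot}&\pair h\eta&\pair h\nu&j&\vp_i(y)&\text{type of }b&\text{step}\\\hline
h&a&-c&c&a&(c,0)&\text{(N1)}\\
2h+K&-a&2a-c&c&c-2a&(2c-4a,0)&\text{(N1)}\\
h+K&a-c&0&2a&a&(a,a)&\text{(N2)}\\
2h+3K&-a-c&2a&2a&c-2a&(c-2a,c+2a)&\text{(N2)}
\end{array}
\]
Crossing a wall of type $n$ does not change $j$. The types in the second and fourth rows come from Lemma \ref{oddlem}. The second crossing produces a vector of type $(c-2a,c-2a)$, and the same lemma shows that its label is $2a$. So all four walls are crossed by steps (N1) or (N2), as required.
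\end{proof}

\section{Appendix II: positivity of the contravariant form}\label{positive}

We prove Proposition \ref{pos}. The idea is the one that Tadi\'c \cite{Ta} used for Speh representations: they occur at the end of a complementary series.

\subsection{Recollections on tensor products}
Let $\F$ be the real closure of the ordered field $\Q(q)$. We work over the algebraically closed field $\F(\sqrt{-1})$, with its conjugation and its absolute value in $\F$. For a module $N$, let $N_a$ be its twist by $e_0\mapsto ae_0$, $f_0\mapsto a^{-1}f_0$.

Fix $r$. The only nontrivial Drinfeld polynomial of $M^{r,s}_a$ is the one at the node $r$. Its inverse roots form a progression $x,x\kappa,\dots,x\kappa^{s-1}$. Here $\kappa$ is a positive power of $q$, and $x$ is proportional to $a^d$ for a nonzero integer $d$. Both $\kappa$ and $d$ are independent of $s$. Write $M(s,x)$ for this module. We use two facts from the work of Nakajima and Hernandez on $T$-systems \cite{N1,H1,H2}.
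\begin{enumerate}
\item[(T1)] The module $M(s+1,x)\otimes M(s-1,x\kappa)$ is simple. See also \cite{KKOP}, which treats all types.
\item[(T2)] The module $M(s,x)\otimes M(s,y)$ is simple if $x/y\in\F$ and $\kappa<x/y<\kappa^{-1}$.
\end{enumerate}
We recall the reason for (T2). Every monomial in the $q$-character of $M(s,x)$, other than the highest one, is right-negative, and its rightmost variable lies at $x\kappa^s$ or beyond. See \cite[Lemma 4.4]{H1}. In twisted types the $q$-character is obtained from the untwisted one by folding \cite{H2}, so the same holds. In the range of (T2), the two highest monomials end strictly before both $x\kappa^s$ and $y\kappa^s$. So the product of the $q$-characters has only one dominant monomial, and the tensor product is simple.

\subsection{The complementary series}
For a tensor product $N$ of KR modules, or a simple module, let $\omega_N$ be the diagonal matrix coefficient of the vector of highest weight. This linear form on $U$ determines, and is determined by, the composition factor containing that weight. So it depends exactly on the Drinfeld polynomials.

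We use induction on $s$. For $s=1$ the proposition is known, see \cite{K3,N2}. Suppose that it holds for $M=M^{r,s}$. For positive $a\in\F$, put $N(a)=M_a\otimes M_{1/a}$ and $\omega_a=\omega_{N(a)}$. For $x\in U$, the value $\omega_a(x)$ is a Laurent polynomial in $a$. The product form pairs $N(a)$ contravariantly with $N(1/a)$. These two modules have the same Drinfeld polynomials. Hence $\omega_a\circ\psi=\omega_{1/a}=\omega_a$.

Define $a_0\in(0,1)$ by $a_0^{2|d|}=\kappa$. By (T2), $N(a)$ is simple for $a_0<a\le1$. For such $a$, the formula
\[\bigl(x(u\otimes u),\,y(u\otimes u)\bigr)_a=\omega_a(\psi(x)y)\]
defines a nondegenerate symmetric form on the space $M\otimes M$ over $\F$. Its Gram matrix is a rational function of $a$ without poles in this interval. So its signature is constant there. At $a=1$ it is the product form, which is positive definite. Hence $\omega_a(\psi(x)x)\ge0$ for all $x\in U\otimes\F$ and $a_0<a\le1$. By continuity, the same holds at $a=a_0$.

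By (T1), $\omega_{a_0}=\omega_X$ for a simple module $X=M^{r,s+1}_b\otimes M^{r,s-1}_{b'}$, where $M^{r,0}$ is trivial. So $X$ has a positive definite Hermitian form that is contravariant for $x\mapsto\psi(\bar x)$. The Hermitian dual of $M^{r,s+1}_b$ is $M^{r,s+1}_{1/\bar b}$, and likewise for the other factor. Thus
\[X\cong M^{r,s+1}_{1/\bar b}\otimes M^{r,s-1}_{1/\bar b'}.\]
The inverse roots of the Drinfeld polynomial of $X$ contain only one progression of ratio $\kappa$ and length $s+1$. Comparing Drinfeld polynomials therefore gives $|b|=1$, and then $|b'|=1$ if $s>1$.

Twisting by a scalar of absolute value one commutes with $x\mapsto\psi(\bar x)$. So the product of the Hermitian extensions of the forms on $M^{r,s+1}$ and $M^{r,s-1}$ is contravariant on $X$. Since $X$ is simple, this product is the positive definite form found above. Restricting it to $M^{r,s+1}\otimes u$ completes the induction.\qed

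\end{document}
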